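\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{question}{Question}
\newenvironment{claimproof}{\begin{proof}}{\renewcommand{\qedsymbol}{$\dashv$}\end{proof}}

\mathchardef\mhyphen="2D
\newcommand{\ACA}{\ensuremath{\mathbf{ACA_0}}}
\newcommand{\ATR}{\ensuremath{\mathbf{ATR_0}}}
\newcommand{\Pioo}{\ensuremath{\mathbf{\Pi^1_1\mhyphen CA_0}}}
\newcommand{\Piot}{\ensuremath{\mathbf{\Pi^1_2\mhyphen CA_0}}}
\newcommand{\PiTR}{\ensuremath{\mathbf{\Pi^1_1\mhyphen TR_0}}}
\newcommand{\DBI}{\ensuremath{\mathbf{\Delta^1_2\mhyphen CA+BI}}}
\newcommand{\SBI}{\ensuremath{\mathbf{\Sigma^1_2\mhyphen DC+BI}}}
\newcommand{\RFN}{\ensuremath{\mathbf{\Pi^1_4\mhyphen}\beta\mathbf{RFN_0}}}
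\newcommand{\TLPP}{\ensuremath{\mathbf{TLPP_0}}}
\newcommand{\NTT}{\ensuremath{\mathbf{NTT}}}
\newcommand{\LTT}{\ensuremath{\mathbf{LTT}}}
\newcommand{\cat}{{}^\frown}
\newcommand{\Next}{\mathrm{Next}}
\newcommand{\Decide}{\mathrm{Decide}}
\newcommand{\Open}{\mathrm{Open}}
\newcommand{\Ask}{\mathrm{Ask}}
\newcommand{\Chk}{\mathrm{Check}}

\begin{document}
\title{Nash-Williams' Tree Theorem in Reverse Mathematics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Better-quasi-orders were invented to prove that infinite trees are well-quasi-ordered by the topological minor relation. For countable trees this theorem of Nash-Williams is a $\Pi^1_2$ sentence. We show that, unlike his theorem on transfinite sequences and unlike Fra\"iss\'e's conjecture, it cannot be proved in {\Pioo}, or even in {\DBI}. Over {\ATR}, the case of trees with degrees at most $4$ implies every $\Pi^1_2$ consequence of these theories, and of $\beta$-model reflection for $\Pi^1_4$ formulas. Laver's labeled version of the theorem implies $\Pi^1_1$ transfinite recursion.
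\end{abstract}

\maketitle

\section{Introduction}

The standard proofs in wqo and bqo theory begin by choosing a minimal counterexample. For sequences, and for arrays on a fixed barrier, the existence of a minimal counterexample is equivalent to {\Pioo} \cite{marcone96}. The unrestricted minimal bad array lemma is equivalent, over {\ATR}, to {\Piot} \cite{fps}.

The theorems have repeatedly turned out to be weaker than their proofs. Towsner \cite{towsner} introduced a $\Pi^1_2$ fragment {\TLPP} of {\Pioo}, in which a path through a tree only has to be leftmost among the paths of a prescribed complexity relative to it. He showed that this fragment proves Nash-Williams' theorem on transfinite sequences and Menger's Theorem for countable graphs, and asked whether either theorem implies it. Pakhomov and Sold\`a \cite{ps} have since shown that {\ATR} suffices for the first. Montalb\'an \cite{montalban} proved Fra\"iss\'e's conjecture in {\Pioo}, and Freund \cite{freund} lowered this bound to a theory a little above {\TLPP} (see also \cite{fkm}). Suzuki and Yokoyama \cite{sy} extended these partially impredicative theories to a hierarchy which exhausts the $\Pi^1_2$ consequences of {\Pioo}.

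In this paper we show that the pattern fails for the first theorem of bqo theory, Nash-Williams' tree theorem \cite{nw}:
\begin{quote}
In any infinite sequence of finite or infinite trees, some tree is a topological minor of a later one.
\end{quote}
We write {\NTT} for its restriction to countable trees in which all degrees are at most $4$. We write {\LTT} for the corresponding case of Laver's extension \cite{laver}, in which the vertices carry labels from a bqo. We measure both against a hierarchy of models: roughly, a model has \emph{order $k+1$} if each $\Pi^1_3$ sentence true in it reflects to a $\beta$-submodel of order $k$. The theory {\RFN} asserts $\beta$-model reflection for $\Pi^1_4$ formulas.

\begin{theorem}\
\begin{enumerate}
\item Over {\ATR}, {\NTT} implies that for every $k$, every set belongs to an $\omega$-model of order $k$ (Theorem \ref{main}).
\item Over {\ATR}, {\NTT} implies every $\Pi^1_2$ sentence provable in {\SBI} or in {\RFN}. In particular it implies {\TLPP} and Fra\"iss\'e's conjecture (Corollary \ref{soundness}).
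\item {\NTT} is not provable in any of {\Pioo}, {\PiTR}, {\DBI} and {\RFN} (Corollary \ref{unprovable}).
\item Over {\ATR}, {\LTT} implies that for every $k$, every set belongs to a $\beta$-model of order $k$. In particular it implies {\Pioo} and {\PiTR} (Theorem \ref{labeled} and Corollary \ref{labeled_cor}).
\end{enumerate}
\end{theorem}

The earlier lower bounds for the tree theorem that we know of, such as the one inherited from Kruskal's Theorem \cite{rw}, are all provable in {\Pioo}. (See \cite{marcone_survey} for a survey of the area.) The graph minor theorem is also unprovable in {\Pioo} \cite{frs}, but the analysis of its proof in \cite{kr} places it within $\mathbf{\Pi^1_1\mhyphen CA+BI}$, which is much weaker than the theories reached here. The minimal bad array lemma is stronger than all of these theories, but as the examples above show, this says nothing about the theorems proved with it.

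We do not prove a matching upper bound.
\begin{question}
What is the exact strength of the tree theorem for countable trees? Does it follow from $\beta$-model reflection for all formulas?
\end{question}

The proof has two main ingredients. The first is a way of approximating leftmost paths. Given an increasing function $X$, we treat a tree as well-founded if it has no path bounded by a tail of $X$. Guesses at the leftmost bounded path change only finitely often at each length, and we record these changes in an infinitely branching term. The second ingredient is a recursion which nests such terms so that infinitely many decisions can be collected into a single set, which is then the subject of further decisions. The result is a sequence of terms whose leaves are labeled by finite approximations to a model of order $k$. If there is no such model, the labels can be replaced by pairs of well-founded trees, and we get a counterexample to {\NTT}.

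Several of the ideas have precedents. The use of fast-growing functions to decide well-foundedness is familiar from Solovay's work \cite{solovay}. Our treatment of functions which grow too slowly adapts an observation of Di Prisco and Todor\v{c}evi\'c about the shift graph on non-dominating sets (see \cite{tv}). Labeled trees are used to record changes of mind in \cite{montalban,km}. The passage to limits is modeled on the computations of Marcone and Montalb\'an with Veblen terms \cite{mm}, and the backtracking resembles that of \cite{bbc}. The last section uses a construction of Pouzet \cite{pouzet}.

We add an informal comparison, which is not used later. Under the usual translation into set theory, $\beta$-models of order $1$ and $2$ correspond to recursively inaccessible and recursively Mahlo universes, and {\RFN} corresponds to $\Pi_3$ reflection with restricted foundation. By \cite{rw} and \cite{js}, Kruskal's Theorem is equivalent to the $\Pi^1_1$ soundness of $\omega$-model reflection for $\Pi^1_3$ formulas. Our lower bound for infinite trees is the same statement with $\beta$-models in place of $\omega$-models and both indices raised by one.

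\section{Notation}

We follow \cite{simpson} for subsystems of second order arithmetic, and write $\mathbf{BI}$ for transfinite induction for all formulas. All $\omega$-models are countable and coded. We regard them as containing functions as well as sets. Unless another theory is named, we work in {\ATR}.

We write $\sigma\sqsubseteq\tau$ if $\sigma$ is an initial segment of $\tau$, and $\sigma\upharpoonright n$ for the first $n$ values of $\sigma$. We fix a computable bijective pairing function with $(j,x)\geq j+x$.

\begin{definition}
Let $p$ be a partial function from $\mathbb{N}$ to $\mathbb{N}$. Its \emph{tag} is $p(0)$, its \emph{body} is the function $p^-(x)=p(x+1)$, and its $j$-th \emph{column} is the function $p^{[j]}(x)=p^-((j,x))$. We write $a\cat p$ for the function with tag $a$ and body $p$.
\end{definition}

From Section \ref{paths} on, a set $Z$ is fixed and is available as an oracle to all computations. A computation which asks for an undefined value of an oracle does not halt. One which halts in $n$ steps has $n>0$, asks only about arguments below $n$, and has output at most $n$.

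\begin{definition}
For a finite list $\vec p$ of partial functions, $T_e(\vec p)$ is the tree of those $\rho\in\mathbb{N}^{<\omega}$ such that the $e$-th machine, with oracles $\rho,\vec p$, does not halt within $|\rho|$ steps.

A finite sequence $\sigma$ \emph{kills} a tree $T$ if there is no $\rho\in T$ with $|\rho|=|\sigma|$ and $\rho(i)\leq\sigma(i)$ for all $i<|\sigma|$.
\end{definition}

The tree $T_e(\vec p)$ shrinks when $\vec p$ is extended. Once $\vec p$ is defined on $[0,m)$, its members of length at most $m$ no longer change. Every $\Pi^0_1$ class of functions relative to $Z,\vec A$ is the set of paths through some $T_e(\vec A)$. Consequently, in {\ACA}, every $\Pi^1_1$ formula is equivalent to one saying that such a tree has no path. In both cases we choose $e$ so that appending further oracles to the list does not change the tree.

If $\sigma$ kills $T$ then so does every extension of $\sigma$. If in addition $\sigma$ is increasing and $a<\sigma(0)$, then $a\cat\sigma$ kills $T$, because $(a\cat\sigma)(i)\leq\sigma(i)$ for $i<|\sigma|$.

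\section{Principles and Models}

To distinguish them from trees of sequences, we call countable connected acyclic graphs \emph{graph trees}.

\begin{definition}
An \emph{embedding} of a graph tree $G$ in a graph tree $H$ is an isomorphism from a subdivision of $G$ to a subgraph of $H$. If the vertices of both are labeled from a quasi-order $Q$, we also require the label of each vertex of $G$ to be $\leq_Q$ the label of its image.

{\NTT} is the statement:
\begin{quote}
If $G_0,G_1,\ldots$ are graph trees with all degrees at most $4$, then there are $i<j$ such that $G_i$ embeds in $G_j$.
\end{quote}
{\LTT} states that, for every countable bqo $Q$, the same holds for graph trees labeled from $Q$.
\end{definition}

An $\omega$-model of {\ACA} is a \emph{$\beta$-model} if every tree in it which has a path has a path in the model.

\begin{definition}
Every $\omega$-model of {\ACA} has \emph{order $0$}. An $\omega$-model $M$ of {\ACA} has \emph{order $k+1$} if, for every $\Pi^1_3$ sentence with parameters which holds in $M$, there is a model $M'$ coded in $M$ such that:
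\begin{itemize}
\item $M$ satisfies that $M'$ is a $\beta$-model,
\item $M'$ contains the parameters and satisfies the sentence, and
\item $M'$ has order $k$.
\end{itemize}

{\RFN} is {\ACA} together with the scheme:
\begin{quote}
Every true $\Pi^1_4$ sentence with parameters holds in some $\beta$-model containing the parameters.
\end{quote}
\end{definition}

Whether $M$ has order $k$ can be decided, uniformly in $k$, from the $\omega$-th jump of $M$, so the definition can be made in {\ATR}. Recall that {\Pioo} is equivalent to the statement that every set belongs to a $\beta$-model \cite[Section VII.2]{simpson}. It therefore follows from {\RFN} and holds in every model of positive order.

The two lemmas of this section relate these models to theories.

\begin{lemma}[\ATR]\label{order_two}
If $M$ has order $2$ and $Z\in M$, then $Z$ belongs to a model of {\SBI} which is a $\beta$-model in the sense of $M$.
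\end{lemma}
\begin{proof}
Let $M'\ni Z$ be a model of order $1$ which is a $\beta$-model in the sense of $M$. Every class of numbers definable over $M'$ is a set of $M$, and every well-ordering of $M'$ is a well-ordering of $M$. So $M'$ satisfies $\mathbf{BI}$.

Suppose $M'$ satisfies the premise $\forall n\forall Y\exists Y'\,\eta(n,Y,Y')$ of an instance of $\Sigma^1_2$ dependent choice. This premise is $\Pi^1_3$, so it holds in some $M''$ which is a $\beta$-model in the sense of $M'$. Choosing the witness with least index in $M''$ at each step gives a sequence which is arithmetic in $M''$. Since $\Sigma^1_2$ statements pass upwards from $M''$ to $M'$, this sequence is as required.
\end{proof}

The next lemma reduces reflection to finite iterations of weaker reflection. Reductions of this kind are standard in proof theory; compare \cite{arai,py}.

\begin{lemma}[\ATR]\label{compactness}
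Let $\chi(Z)$ be a $\Pi^1_3$ formula with no other free variables. If for every $k$ some model of order $k$ satisfies $\exists Z\chi(Z)$, then $\RFN+\exists Z\chi(Z)$ is consistent.
\end{lemma}
\begin{proof}
The model of order $k+1$ satisfies {\Pioo} and ``some $\beta$-model of order $k$ satisfies $\exists Z\chi(Z)$''. By compactness there is a countable model $\mathcal{N}$ of {\Pioo} containing a nonstandard number $c$ and sets $Z,M_0$ such that, in $\mathcal{N}$, $M_0$ is a $\beta$-model of order $c$ which contains $Z$ and satisfies $\chi(Z)$.

We build increasing finite collections $\mathcal{S}_i$ of sets of $\mathcal{N}$ and $\Phi_i$ of $\Pi^1_3$ sentences. The sentences in $\Phi_i$ have set parameters from $\mathcal{S}_i$ and number parameters from $\mathcal{N}$. We also choose $M_i$ so that, in $\mathcal{N}$, $M_i$ is a $\beta$-model of order $c-j$ for some $j\leq i$ which contains $\mathcal{S}_i$ and satisfies $\Phi_i$. Start with $\mathcal{S}_0=\{Z\}$ and $\Phi_0=\{\chi(Z)\}$, and eventually carry out each instance of the following steps.
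\begin{enumerate}
\item Add to $\mathcal{S}_i$ a given set which is arithmetically definable from its members.
\item Given $\forall Y\exists Y'\theta(Y,Y')$ in $\Phi_i$, where $\theta$ is $\Pi^1_1$, and given $Y\in\mathcal{S}_i$, add to $\mathcal{S}_i$ a witness $Y'$ from $M_i$.
\item Given a $\Pi^1_4$ sentence $\forall Y\neg\psi(Y)$ with parameters in $\mathcal{S}_i$, choose in $M_i$ a $\beta$-model $M'$ of the next lower order which contains $\mathcal{S}_i$ and satisfies $\Phi_i$. If $M'$ satisfies the sentence, add its code to $\mathcal{S}_i$. Otherwise choose $Y$ such that $M'\vDash\psi(Y)$, add $Y$ to $\mathcal{S}_i$ and $\psi(Y)$ to $\Phi_i$, and set $M_{i+1}=M'$.
\end{enumerate}
In all other cases $M_{i+1}=M_i$.

Let $\mathcal{S}$ have the numbers of $\mathcal{N}$ and the sets $\bigcup_i\mathcal{S}_i$. By (1) it satisfies {\ACA}. A $\Pi^1_1$ statement passes from $M_i$ up to $\mathcal{N}$, and from $\mathcal{N}$ down to $\mathcal{S}$. So by (2), $\mathcal{S}$ satisfies every $\Phi_i$, and the models added in (3) are $\beta$-models in the sense of $\mathcal{S}$. A $\Pi^1_4$ sentence true in $\mathcal{S}$ cannot have fallen under the second case of (3), so it is reflected.
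\end{proof}

\section{Terms and Trees}\label{terms}

We will not construct graph trees directly. Instead we construct terms, and compare them by a relation which rules out embeddings and is preserved by substitution.

\begin{definition}
Fix a finite set of \emph{colors}, and a set $V$ of \emph{variables} carrying two relations ${\to}\subseteq{\Rightarrow}$. A \emph{term over $V$} is a countable well-founded rooted tree whose edges are colored and some of whose leaves are labeled by variables. A term consisting of one labeled leaf is identified with its variable. A term without variables is \emph{closed}.

The \emph{subterms} of $t$ are the terms rooted at its nodes, including $t$ itself. A \emph{$c$-child} of $t$ is a subterm joined to the root by an edge of color $c$. If $g$ assigns terms to the variables of $t$, then $t[g]$ is the result of substituting them.
\end{definition}

\begin{definition}
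We define $s\rhd t$ and $s\unrhd t$ by recursion on the pair $(s,t)$. Say that $s$ \emph{clashes} with $t$ if, for some color $c$, there is a $c$-child $a$ of $s$ such that $a\rhd b$ for every $c$-child $b$ of $t$.

$s\rhd t$ holds if one of the following does:
\begin{enumerate}
\item $s$ and $t$ are variables and $s\to t$,
\item $a\unrhd t$ for some child $a$ of $s$,
\item $t$ is not a variable, $s\rhd b$ for every child $b$ of $t$, and $s$ clashes with $t$.
\end{enumerate}
$s\unrhd t$ holds if $s\rhd t$ or one of the following does:
\begin{enumerate}\setcounter{enumi}{3}
\item $s$ and $t$ are variables and $s\Rightarrow t$,
\item $t$ is not a variable and $s\rhd b$ for every child $b$ of $t$.
\end{enumerate}
\end{definition}

The intended meaning is that $s\rhd t$ certifies that $s$ does not embed in $t$, while $s\unrhd t$ certifies that $s$ does not embed in any proper subterm of $t$. Note that $s$ clashes with $t$ whenever some color occurs at the root of $s$ but not at the root of $t$. For any countable family of terms, {\ATR} provides the two relations on their subterms as sets. Inductions involving these relations are therefore arithmetic.

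\begin{lemma}[\ATR]\label{calculus}\
\begin{enumerate}
\item[(a)] Let $s,t$ be terms which are not variables. Suppose that for each variable $y$ in $t$, some child of $s$ is a variable $x$ with $x\Rightarrow y$. If $s$ clashes with every proper non-variable subterm of $t$, then $s\unrhd t$. If $s$ also clashes with $t$, then $s\rhd t$.
\item[(b)] If $t$ is closed, then $t\unrhd t$, and $t\rhd t'$ for every proper subterm $t'$ of $t$.
\item[(c)] Suppose that for all variables $x$ in $s$ and $y$ in $t$, $x\to y$ implies $g(x)\rhd h(y)$ and $x\Rightarrow y$ implies $g(x)\unrhd h(y)$. Then $s\rhd t$ implies $s[g]\rhd t[h]$, and $s\unrhd t$ implies $s[g]\unrhd t[h]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), induction on proper subterms $t'$ of $t$ gives $s\rhd t'$, by clause (2) for variables and clause (3) otherwise. Then apply (5) or (3) to $t$.

For (b), we use induction on $t$. A proper subterm $t'$ lies in a child $a$, and $a\unrhd t'$ by the inductive hypothesis. So $t\rhd t'$ by (2), and $t\unrhd t$ by (5).

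For (c), we use induction on $(s,t)$. Clauses (1) and (4) are covered by the assumption. The other clauses are preserved because the $c$-children of a non-variable term $t[h]$ are exactly the terms $b[h]$ for $c$-children $b$ of $t$, and similarly for $s$.
\end{proof}

To turn a term into a graph tree we replace each node by a ray. An embedding must send a ray to a ray, and this forces it to treat all the children of a node together.

\begin{lemma}[\ATR]\label{coding}
Let $\leq_Q$ be a quasi-order on $V$ such that $x\to y$ implies $x\not\leq_Qy$, and add a new element $*$ incomparable to the others. We can assign uniformly to each term $t$ a labeled graph tree $G(t)$, with all degrees at most $4$, so that if $s\rhd t$ then $G(s)$ does not embed in $G(t)$. If $t$ is closed then all labels of $G(t)$ are $*$.
\end{lemma}
\begin{proof}
Number the colors $1,\ldots,\ell$. Let $H_c$ be a path with $\ell$ vertices, rooted at its first vertex, with one more leaf attached to the $c$-th vertex. These rooted trees all have the same size, and no two are isomorphic.

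$G(t)$ has a \emph{spine}, a ray $v_0v_1\cdots$ starting at the root. If $t$ is a variable, the vertices of the spine are labeled $t$; otherwise they are labeled $*$. If $t$ has children, list them as $a_0,a_1,\ldots$ with each child appearing infinitely often, and let $c_n$ be the color of $a_n$. Join $v_n$ to the root of a copy of $G(a_n)$ and to the root of a copy of $H_{c_n}$, whose vertices are labeled $*$. Since $t$ is well-founded, every ray in $G(t)$ eventually runs along a copy of the spine of some subterm.

Suppose $\pi$ embeds $G(s)$ in $G(t)$. Say that a subterm $s'$ of $s$ is \emph{matched} to a subterm $t'$ of $t$ if $\pi$ sends some copy of the spine of $s'$ to a ray which eventually runs along a copy of the spine of $t'$. Certainly $s$ is matched to some subterm of $t$. By the labels, if $s'$ is matched to $t'$ then either neither is a variable, or both are and $s'\leq_Qt'$.

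\begin{claim}
If $s'$ is matched to $t'$, then each $c$-child $a$ of $s'$ is matched to a subterm of a $c$-child of $t'$.
\end{claim}
\begin{claimproof}
Choose $n$ with $a_n=a$ so large that $\pi(v_{n-1}),\pi(v_n),\pi(v_{n+1})$ lie in this order on the spine of $t'$. The four components of $G(s)-v_n$ are sent into distinct components of $G(t)-\pi(v_n)$, and the two along the spine are sent to the two along the spine. The remaining components at $\pi(v_n)$ are a copy of $G(b)$, for some $c'$-child $b$ of $t'$, and a copy of $H_{c'}$. Since $G(a)$ is infinite, it goes into $G(b)$, so $a$ is matched to a subterm of $b$. Then $H_c$ goes into $H_{c'}$. These have the same size, so $\pi$ is an isomorphism between them preserving the root, and $c=c'$.
\end{claimproof}

We show by induction on $(s',t')$ that if $s'\rhd t'$ then $s'$ is not matched to any subterm of $t'$, and that if $s'\unrhd t'$ then $s'$ is not matched to any proper subterm of $t'$. Clause (1) is handled by the labels, (4) is trivial, and (5) is immediate from the inductive hypothesis. For (2), if $s'$ were matched to a subterm of $t'$, the claim would match $a$ to a proper subterm of $t'$. For (3), the inductive hypothesis excludes the proper subterms of $t'$, and the clash together with the claim excludes $t'$ itself. It follows that $s\rhd t$ fails.
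\end{proof}

\section{Approximating Leftmost Paths}\label{paths}

Our variables will be finite approximations to a list of functions, together with an approximation to a tail of an increasing function $X$.

\begin{definition}
A \emph{condition} of \emph{arity} $r$ is a tuple $u=(m_u,\sigma_u,\vec p_u)$ such that:
\begin{itemize}
\item $m_u$ is a number, the \emph{quality} of $u$,
\item $\sigma_u$ is a strictly increasing finite sequence with $|\sigma_u|>m_u$,
\item $\vec p_u$ is a list of $r$ finite partial functions, the \emph{entries} of $u$, each defined at least on $[0,m_u]$.
\end{itemize}

A condition $v$ of arity at least $r$ \emph{extends} $u$ if $\sigma_u\sqsubseteq\sigma_v$ and each entry of $u$ is contained in the corresponding entry of $v$. There is no requirement on the qualities.

For conditions of the same arity, we write $u\Rightarrow v$ if $m_u\leq m_v$, each entry of $u$ is contained in the corresponding entry of $v$, and
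\[\sigma_u(0)<\sigma_v(0),\qquad\sigma_u\sqsubseteq\sigma_u(0)\cat\sigma_v.\]
We write $u\to v$ if in addition $m_u<m_v$.

A family of terms $F(u)$ indexed by conditions is \emph{descending} if $u\to v$ implies $F(u)\rhd F(v)$ and $u\Rightarrow v$ implies $F(u)\unrhd F(v)$.
\end{definition}

So when we follow an arrow, the entries grow and $X$ is shifted by one place. The tags of the entries are always defined, and they never change.

\begin{definition}
A \emph{test} is a $Z$-computable set $V$ of conditions, all of the same arity, such that whenever $u\in V$:
\begin{itemize}
\item every extension of $u$ with the same arity and with quality at most $m_u$ is in $V$, and
\item $(m_u,a\cat\sigma_u,\vec p_u)\in V$ for every $a<\sigma_u(0)$.
\end{itemize}
The \emph{$V$-spares} of a condition $u$ are the members of $V$ of quality $0$ which extend $u$.
\end{definition}

Spares are used to meet the assumption on variables in Lemma \ref{calculus}(a). Whenever we attach them to a node as children, we use a color reserved for this purpose.

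\begin{lemma}\label{spares}
If $u\Rightarrow v$ and $y\in V$ extends $v$, then $x\Rightarrow y$ for some $V$-spare $x$ of $u$.
\end{lemma}
\begin{proof}
Take $x=(0,\sigma_u(0)\cat\sigma_y,\vec p_y)$.
\end{proof}

For the rest of this section, fix an arity $r$ and let $T(\vec p)$ be the tree obtained by applying a fixed $T_e$ to a fixed selection of the $r$ entries and their bodies.

\begin{definition}
$D_T$ is the test consisting of the conditions $(m,\sigma,\vec p,z)$ of arity $r+1$ such that either:
\begin{itemize}
\item $z(0)=0$ and $\sigma$ kills $T(\vec p)$, or
\item $z(0)=1$ and $z^-\upharpoonright m\in T(\vec p)$.
\end{itemize}
\end{definition}

\begin{lemma}[\ATR]\label{basic}
There is a uniformly $Z$-computable descending family of terms $B_T(u)$ over $D_T$, indexed by the conditions of arity $r$, such that every variable in $B_T(u)$ extends $u$ and has quality at most $m_u$. The height of $B_T(u)$ is bounded by a function of $\sigma_u(m_u)$. Neither this function nor the set of colors depends on $T$ or $r$.
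\end{lemma}
\begin{proof}
The \emph{numeral} $0$ is an unlabeled leaf, and the numeral $n+1$ has the numeral $n$ as its only child, in a color used for nothing else. By Lemma \ref{calculus}(b), $n\rhd n'$ whenever $n>n'$.

For a condition $w=(m,\sigma,\vec p)$, let $A(w)$ be the set of all $\eta\upharpoonright m$, where $\eta\in T(\vec p)$ has length $|\sigma|$ and is bounded pointwise by $\sigma$. This set is finite, and it is empty iff $\sigma$ kills $T(\vec p)$. It can only shrink when $w$ is extended with the same quality. Call an extension $w'$ of $w$ with the same quality and arity a \emph{revision} if $A(w')\neq A(w)$.

By recursion on $|A(w)|$, let $C(w)$ be the term with the following children:
\begin{itemize}
\item the $D_T$-spares of $w$,
\item $C(w')$ for each revision $w'$ of $w$, with color \emph{revise},
\item if $A(w)=\emptyset$, the variable $(m,\sigma,\vec p,0^{m+1})$, with color \emph{dead},
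\item if $A(w)\neq\emptyset$, the terms $E_0(w),\ldots,E_m(w)$, with color \emph{alive}.
\end{itemize}
Here $0^{m+1}$ is a sequence of $m+1$ zeros. To define $E_i(w)$, let $\rho$ be the leftmost member of $A(w)$. The children of $E_i(w)$ are the $D_T$-spares of $w$ and, in three new colors, the variable $(i,\sigma,\vec p,1\cat(\rho\upharpoonright i))$ and two numerals. The numerals are $i$ and $\rho(i)$ if $i<m$, and they are $m+1$ and $0$ if $i=m$. Every variable in $C(w)$ extends $w$ and has quality at most $m$.

\begin{claim}
If $w\to w'$ then $C(w)\rhd C(w')$.
\end{claim}
\begin{claimproof}
We use induction on $|A(w)|$, for all $w'$ at once. By Lemmas \ref{calculus}(a) and \ref{spares}, it is enough to show that $C(w)$ clashes with each non-variable subterm of $C(w')$. Since $C(w)$ has a \emph{dead} or an \emph{alive} child, we only need to consider subterms of the form $C(w'')$. For these, $w\to w''$. So it is enough to show that $C(w)$ clashes with $C(w')$ whenever $w\to w'$.

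Write $w=(m,\sigma,\vec p)$ and $w'=(m',\sigma',\vec p\,')$. The condition $w^*=(m,\sigma(0)\cat\sigma',\vec p\,')$ extends $w$. If it is a revision of $w$, then $w^*\to w''$ for every revision $w''$ of $w'$, and the inductive hypothesis gives a clash in the color \emph{revise}. So assume $A(w^*)=A(w)$. If this set is empty, there is a clash in the color \emph{dead}, because $(m,\sigma,\vec p,0^{m+1})\to(m',\sigma',\vec p\,',0^{m'+1})$.

Otherwise, let $\rho$ be its leftmost member. Since $\rho\in A(w^*)$, some $\eta\sqsupseteq\rho$ in $T(\vec p\,')$ of length $|\sigma'|+1$ is bounded by $\sigma(0)\cat\sigma'$. Then $\eta\upharpoonright|\sigma'|$ is bounded by $\sigma'$, so $\eta\upharpoonright m'\in A(w')$. Hence the leftmost member $\rho'$ of $A(w')$ either extends $\rho$ or lies to its left. Let $i\leq m$ be the length of the longest common initial segment of $\rho$ and $\rho'$. Then $E_i(w)$ clashes with $E_l(w')$ for every $l\leq m'$:
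\begin{itemize}
\item if $l>i$, because $(i,\sigma,\vec p,1\cat(\rho\upharpoonright i))\to(l,\sigma',\vec p\,',1\cat(\rho'\upharpoonright l))$,
\item if $l<i$ or $l=i=m$, by the first numerals (note that $l<m'$),
\item if $l=i<m$, by the second numerals, since $\rho(i)>\rho'(i)$.
\end{itemize}
It also clashes with every numeral. So $E_i(w)\rhd E_l(w')$ for every $l$, by Lemmas \ref{calculus}(a) and \ref{spares}, and there is a clash in the color \emph{alive}.
\end{claimproof}

Let $B_T(u)$ have as children the $D_T$-spares of $u$ and, in one more new color, the term $C(u)$. Because of this color, $B_T(u)$ clashes with every proper non-variable subterm of $B_T(v)$. When $u\to v$, the claim shows that it also clashes with $B_T(v)$. So the family is descending. The bound on the height follows from $m\leq\sigma(m)$ and $|A(w)|\leq(\sigma(m)+1)^m$.
\end{proof}

\section{Nested Limits}\label{limits}

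Throughout this section, fix a number $K$. We first describe the construction informally.

Imagine a process which lists the members of a model, carrying out one task at each step. The simplest task is to decide whether a tree has a path, using Lemma \ref{basic}. To reflect a $\Pi^1_3$ sentence $\forall Y\exists Y'\theta$, the process opens an inner list, which is meant to become a model of that sentence. When the inner list needs a witness for some $Y$, the process sets the inner list aside, \emph{claims} in the outer list that $Y$ has no witness, and continues the outer list. From time to time it checks this claim. If the claim survives all checks, the sentence is false in the outer model and need not be reflected. If a check fails, we have found a witness, and we return it to the inner list. Lists are nested in this way to depth $K$.

Of course the process never finishes an infinite list. We run it only for as long as the quality of a condition allows. When the quality reaches $0$, we form a node with one child for each list which is still open, and in that child we continue as if that list had been finished. The point is that a longer run has made strictly more progress on at least one of these lists, and this will give a clash.

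\subsection{The Tests}

The \emph{tasks} are the expressions $\Decide(e)$, $\Open(e)$, $\Chk(i,l)$ and $\Ask(l)$. Assign a task to each number $n$, computably, so that each task is assigned infinitely often and the numbers $i,l$ in the task of $n$ are less than $n$.

\begin{definition}
An \emph{address} of \emph{depth} $d\leq K$ is a sequence $\alpha=\langle n_0,\ldots,n_d\rangle$ such that $n_i$ has an $\Open$ task for each $i<d$. The task of $\alpha$ is the task of $n_d$. We write
\[\alpha^+=\langle n_0,\ldots,n_{d-1},n_d+1\rangle,\qquad\hat\alpha=\langle n_0,\ldots,n_{d-2},n_{d-1}+1\rangle,\]
the latter when $d>0$. A possibly empty sequence $\gamma$ is an \emph{opening} if $\gamma\cat\langle0\rangle$ is an address.
\end{definition}

We divide the entries of a condition of arity $n_0+\cdots+n_d$ into consecutive \emph{blocks} $0,\ldots,d$, of lengths $n_0,\ldots,n_d$. These are the open lists. We write $n=n_d$, we write $\vec p=p_0,\ldots,p_{n-1}$ for the last block, and we write $\vec q$ for all the earlier entries.

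\begin{definition}
The entry $p_i$ is a \emph{claim} if the task of $i$ is $\Open(e)$ for some $e$ and $p_i(0)\neq0$. In this case we set
\[S_i(z)=T_e(p_i^-,z^-,\vec q,p_0,\ldots,p_{i-1}).\]
The test $R_\alpha$ consists of the conditions $(m,\sigma,\vec q,\vec p,z)$ such that, for $i=z(0)$, we have $i<n$, $p_i$ is a claim, and $\sigma$ kills $S_i(z)$.
\end{definition}

Thus $R_\alpha$ says that $z$ refutes a claim in the last block. Next we define a test $W_\alpha$, which says that a new entry carries out the task of $\alpha$, and a test $L_\gamma$, which says that the columns of a new entry form a finished list.

\begin{definition}
We define $W_\alpha$ for addresses $\alpha$ and $L_\gamma$ for openings $\gamma$ together, starting with the longest sequences. A condition $(m,\sigma,\vec q,\vec p,z)$ is in $W_\alpha$ if it meets the requirement for the task of $\alpha$:
\begin{itemize}
\item $\Decide(e)$: it is in $D_T$, where $T=T_e(\vec q,\vec p)$.
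\item $\Chk(i,l)$: if $p_i$ is a claim then $z^-\upharpoonright m\in S_i(p_l)$.
\item $\Open(e)$: if $d<K$ and $z(0)=0$, then it is in $L_\alpha$.
\item $\Ask(l)$: if $d>0$, then $(m,\sigma,\vec q,1\cat p_l^-,z)\in R_{\hat\alpha}$.
\end{itemize}
If $\vec q$ has as many entries as the sum of the numbers in $\gamma$, then a condition $(m,\sigma,\vec q,z)$ is in $L_\gamma$ if $z(0)=0$ and, for every $j<m$,
\[(m-1-j,\sigma,\vec q,z^{[0]},\ldots,z^{[j]})\in W_{\gamma\cat\langle j\rangle}.\]
We write $L$ for $L_{\langle\rangle}$.
\end{definition}

The closure properties of a test are inherited at each step, so these are all tests. Finally we describe the possible states of the process.

\begin{definition}
$U_{\langle0\rangle}$ is the set of all conditions of arity $0$. If the address $\alpha$ is an opening, then $U_{\alpha\cat\langle0\rangle}=U_\alpha$. For every address $\alpha$,
\[U_{\alpha^+}=\{(m,\sigma,\vec q,\vec p,z)\in W_\alpha\mid(m+1,\sigma,\vec q,\vec p)\in U_\alpha\}.\]

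For $u\in U_\alpha$ and $i\leq d$, we define $\lambda_i(u)$ to have quality $n_i$ and sequence $\sigma_u$. Its entries are the blocks of $u$ before block $i$, followed by one entry $z$. This entry has tag $0$, its first $n_i$ columns are the entries of block $i$, and its other columns are empty.
\end{definition}

Each $U_\alpha$ is a test, and therefore
\begin{equation}\label{step}
\text{if }u\in U_\alpha\text{, and }y\in W_\alpha\text{ extends }u\text{ with }m_y<m_u\text{, then }y\in U_{\alpha^+}.
\end{equation}
In a member of $U_\alpha$, an entry which is followed by $h$ others passes its test with quality at least $h$, and $\sigma$ is longer than the list of entries. In particular the $j$-th entry of block $i$ passes its test with quality $n_i-1-j$. Since $(j,x)\geq j+x$, the last entry of $\lambda_i(u)$ is defined on $[0,n_i]$. So $\lambda_i(u)$ is a condition, and it belongs to $L_{\alpha\upharpoonright i}$.

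\subsection{The Terms}

For each address $\alpha$ and each $u\in U_\alpha$ we define a term $P_\alpha(u)$. Its variables come from the disjoint union of $R_\alpha$, whose members we call \emph{returns}, and the tests $L_{\alpha\upharpoonright i}$ for $i\leq d$, whose members we call variables of \emph{sort $i$}. There are no arrows between different parts of this union. The definition is by recursion on $m_u$, and we verify at the same time that:
\begin{enumerate}
\item[(I)] Every return in $P_\alpha(u)$ extends $u$ and has quality at most $m_u$.
\item[(II)] Every variable of sort $i$ in $P_\alpha(u)$ extends $\lambda_i(u)$ and has quality in the interval $[n_i,n_i+m_u]$.
\end{enumerate}
We use the colors of Lemma \ref{basic} and new colors $[d,i]$ for $i\leq d\leq K$.

\begin{definition}
If $m_u=0$, the children of $P_\alpha(u)$ are the $R_\alpha$-spares of $u$ and, for each $i\leq d$, the variable $\lambda_i(u)$ with color $[d,i]$.

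Suppose $u=(m+1,\sigma,\vec q,\vec p)$, and let $u'=(m,\sigma,\vec q,\vec p)$. Call $y\in W_\alpha$ a \emph{successor} of $u$ if it extends $u$, has quality at most $m$, and its last entry is not a claim. For such $y$, the term $P_{\alpha^+}(y)$ is already defined, by \eqref{step}. By (I), each of its returns has the form $(m',\sigma',\vec q\,',\vec p\,',p_n,z)$ where $p_n$ is not a claim. Deleting $p_n$ therefore leaves a member of $R_\alpha$. Let $\Next(y)$ be $P_{\alpha^+}(y)$ with this deletion made in every return.

We now define $P_\alpha(u)$ according to the task of $\alpha$.
\begin{enumerate}
\item \emph{$\Decide(e)$.} Take $B_T(u')$, where $T=T_e(\vec q,\vec p)$, and replace each variable $y$ by $\Next(y)$.

\item \emph{$\Chk(i,l)$, where $p_i$ is a claim.} Take $B_T(u')$, where $T=S_i(p_l)$. Replace each variable $y=(m',\sigma',\vec q\,',\vec p\,',z)$ by $\Next(y)$ if $z(0)=1$, and by the return $(m',\sigma',\vec q\,',\vec p\,',i\cat(p'_l)^-)$ if $z(0)=0$.

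\item \emph{$\Open(e)$, where $d<K$.} Take $P_{\alpha\cat\langle0\rangle}(u')$, which has no returns because $R_{\alpha\cat\langle0\rangle}$ is empty. Replace each variable $y$ of sort $d+1$ by $\Next(y)$.

\item \emph{$\Ask(l)$, where $d>0$.} The condition $\hat u=(m,\sigma,\vec q,1\cat p_l^-)$ is in $U_{\hat\alpha}$, since an $\Open$ task places no requirement on an entry with tag $1$. Take $P_{\hat\alpha}(\hat u)$, and replace each return $(m',\sigma',\vec q\,',p,z)$ by $\Next(y)$, where
\[y=(m',\sigma',\vec q\,',p_0,\ldots,p_{l-1},\,p_l(0)\cat p^-,\,p_{l+1},\ldots,p_{n-1},z).\]

\item \emph{All other cases.} Take the variable $y=(m,\sigma,\vec q,\vec p,0^{m+1})$ and replace it by $\Next(y)$.
\end{enumerate}
\end{definition}

We must check that $\Next$ is applied only to successors of $u$. In cases (1) and (2) this follows from Lemma \ref{basic}, and in case (5) it is clear. In case (3), $y$ is in $L_\alpha$, so its last tag is $0$, and by (II) it extends $u$ and has quality at most $m$. In case (4), the return extends $\hat u$ and has quality at most $m$, by (I). So $p$ has tag $1$ and $p^-\supseteq p_l^-$. Hence $y$ extends $u$, and $y\in W_\alpha$ precisely because the return is in $R_{\hat\alpha}$.

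Properties (I) and (II) are clear when $m_u=0$. Otherwise, each return of $P_\alpha(u)$ comes from some $\Next(y)$ or is introduced in case (2), and (I) follows. Each variable of sort $i$ comes from one of $P_{\alpha^+}(y)$, $P_{\alpha\cat\langle0\rangle}(u')$ and $P_{\hat\alpha}(\hat u)$. In each of these, the argument has quality at most $m$, its $\lambda_i$ extends $\lambda_i(u)$, and the $i$-th number of the address is $n_i$ or $n_i+1$. This gives (II).

The terms are uniformly $Z$-computable. If the increasing function $h$ bounds the heights in Lemma \ref{basic}, then induction on $m_u$ shows that $P_\alpha(u)$ has height at most $2^{m_u}h(\sigma_u(m_u))$. In particular it is well-founded.

A \emph{marker of depth $d'$} is a subterm with a child of color $[d',0]$. It has exactly one child of color $[d',i]$ for each $i\leq d'$, which we call its \emph{$i$-th slot}. The $i$-th slot is \emph{open} if it is a variable of sort $i$.

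\begin{lemma}\label{markers}
Every marker in $P_\alpha(u)$ satisfies one of the following:
\begin{enumerate}
\item[(A)] For some $i\leq d$, it has open slots $0,\ldots,i$, and slot $i$ has quality greater than $n_i$.
\item[(B)] It has open slots $0,\ldots,d$, and either its depth is greater than $d$ or $m_u=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $m_u$. If $m_u=0$, the only marker is the term itself, which satisfies (B). Suppose $m_u>0$. The terms $B_T$ contain no markers, and the substitutions in the definition leave variables of sort at most $d$ in place. So there are three possible sources for a marker.

If it comes from $P_{\alpha^+}(y)$, then (A) for $\alpha^+$ implies (A) for $\alpha$. So does (B) for $\alpha^+$, since slot $d$ then has quality at least $n_d+1$ by (II). If it comes from $P_{\hat\alpha}(\hat u)$, the same argument applies with $d-1$ in place of $d$. If it comes from $P_{\alpha\cat\langle0\rangle}(u')$, then either (A) holds there with $i\leq d$, and it still holds, or the marker has open slots $0,\ldots,d+1$ there, and it satisfies (B) for $\alpha$.
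\end{proof}

\begin{lemma}[\ATR]\label{descending}
For every address $\alpha$, the family $P_\alpha$ is descending.
\end{lemma}
\begin{proof}
Let $u\Rightarrow v$ be in $U_\alpha$. We use induction on $m_u$, for all $\alpha$ and $v$ at once.

Suppose $m_u=0$. We apply Lemma \ref{calculus}(a). If $y$ is a return in $P_\alpha(v)$, then $x\Rightarrow y$ for one of the spares $x$, by (I) and Lemma \ref{spares}. If $y$ has sort $i$, then $\lambda_i(u)\Rightarrow y$ by (II). If $m_v=0$ then $P_\alpha(v)$ has no proper non-variable subterms, so $P_\alpha(u)\unrhd P_\alpha(v)$.

Now let $m_v>0$, and let $t$ be any non-variable subterm of $P_\alpha(v)$. If $t$ is not a marker of depth $d$, there is a clash in the color $[d,0]$. If it is, then it satisfies (A) of Lemma \ref{markers}, so for some $i$ its $i$-th slot is a variable $y$ with $\lambda_i(u)\to y$. This is a clash in the color $[d,i]$. Hence $P_\alpha(u)\rhd P_\alpha(v)$.

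Suppose $m_u>0$. Corresponding entries of $u$ and $v$ have the same tags, so the same case of the definition applies to both. That case has the form $P_\alpha(u)=s[g]$, $P_\alpha(v)=t[h]$. We have $s\unrhd t$, and $s\rhd t$ if $u\to v$. This holds by Lemma \ref{basic} in cases (1) and (2), by the inductive hypothesis in cases (3) and (4), and trivially in case (5).

It remains to check the assumption of Lemma \ref{calculus}(c). Let $x$ in $s$ and $y$ in $t$ satisfy $x\Rightarrow y$. They belong to the same test and have the same tags, so they are treated in the same way. If both are left in place, or both are replaced by returns in case (2), then the arrow between them is preserved. Otherwise they are replaced by $\Next(x^*)$ and $\Next(y^*)$ for successors $x^*$ of $u$ and $y^*$ of $v$. Here $x^*=x$ and $y^*=y$ except in case (4), where the additional entries are taken from $u$ and from $v$ respectively. So $x^*\Rightarrow y^*$, and $x^*\to y^*$ if $x\to y$. Since $m_{x^*}<m_u$, the inductive hypothesis gives the required relation between $P_{\alpha^+}(x^*)$ and $P_{\alpha^+}(y^*)$. Deleting an entry from the returns preserves arrows, so by Lemma \ref{calculus}(c) the same relation holds between $\Next(x^*)$ and $\Next(y^*)$.
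\end{proof}

\begin{theorem}[\ATR]\label{sequence}
There is a sequence $t_0,t_1,\ldots$ of terms over $L$, using finitely many colors in all, such that $t_n\rhd t_{n'}$ whenever $n<n'$.
\end{theorem}
\begin{proof}
For each increasing $\sigma$ with $1\leq|\sigma|\leq\sigma(0)+1$ we define a term $t_\sigma$. Its children are the $L$-spares of the condition $(0,\sigma)$, together with:
\begin{itemize}
\item if $|\sigma|\leq\sigma(0)$, the terms $t_{\sigma\cat\langle a\rangle}$ for $a>\max\sigma$, with a new color \emph{wait},
\item if $|\sigma|=\sigma(0)+1$, the term $P_{\langle0\rangle}((\sigma(0),\sigma))$, with a new color \emph{run}.
\end{itemize}
Since $R_{\langle0\rangle}$ is empty, this is a term over $L$, and all its variables extend $(0,\sigma)$.

We show by induction on $\sigma(0)+1-|\sigma|$ that if $(0,\sigma)\Rightarrow(0,\tau)$ and $|\sigma|\leq|\tau|$, then $t_\sigma\rhd t_\tau$. The assumptions persist when $\tau$ is extended, and the two new colors occur only at terms of the form $t_{\tau'}$. So by Lemmas \ref{calculus}(a) and \ref{spares} it is enough to find a clash with $t_\tau$ itself.

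If $|\sigma|=\sigma(0)+1$, there is a clash in the color \emph{run}: either $t_\tau$ has no such child, or $(\sigma(0),\sigma)\to(\tau(0),\tau)$ and Lemma \ref{descending} applies. Otherwise let $a=\tau(|\sigma|-1)$. By the inductive hypothesis, $t_{\sigma\cat\langle a\rangle}\rhd b$ for every \emph{wait} child $b$ of $t_\tau$.

Now take $t_n=t_{\langle n\rangle}$.
\end{proof}

\section{Lower Bounds on the Tree Theorem}

We keep $Z$ and $K$ fixed. A \emph{chain} is an infinite sequence $x_0\to x_1\to\cdots$ in $L$. The entries of a chain converge to a total function $N$. The function $X(j)=\sigma_{x_j}(0)$ is strictly increasing, and $\sigma_{x_j}$ is an initial segment of the tail $X(j),X(j+1),\ldots$.

\begin{definition}
Fix a chain. A function $f$ is \emph{$X$-bounded} if there is a $j$ such that $f(t)\leq X(j+t)$ for all $t$.

A list $\vec A$ of total functions \emph{passes} a test $V$ if, for all $m$ and $j$, there is a condition $(m,\sigma,\vec p)\in V$ such that $\sigma$ is an initial segment of $X(j),X(j+1),\ldots$ and $\vec p$ is contained in $\vec A$.

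For a function $M$, we write $[M]$ for the collection of the bodies of its columns.
\end{definition}

The closure properties of tests imply that $N$ passes $L$. If $\vec A,M$ passes $L_\gamma$, then $\vec A,M^{[0]},\ldots,M^{[n]}$ passes $W_{\gamma\cat\langle n\rangle}$ for every $n$. For functions which pass a test, the requirement ``$z^-\upharpoonright m\in T$'' means that $z^-$ is a path through $T$. The requirement ``$\sigma$ kills $T$'' implies that $T$ has no $X$-bounded path. In particular, a $\Decide$ task produces a path whenever there is an $X$-bounded one.

We need $X$ to bound everything computable from finitely many columns of $N$. Consider the computation of the $e$-th machine on input $a$ with oracles $N^{[0]},\ldots,N^{[l-1]}$. We can find a tree which has the zero function as a path if this computation diverges, and has no path otherwise. The tag of a column which decides this tree tells us whether the computation converges. So there is a Turing functional $\Gamma$, independent of the chain, such that $\Gamma^N$ is total and $\Gamma^N(t)$ bounds the running times of all such convergent computations with $e,a,l\leq t$.

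\begin{lemma}[\ATR]\label{model}
Given a chain for which $\Gamma^N$ is $X$-bounded, $[N]$ is a model of order $K$ containing $Z$. Every tree in $[N]$ with an $X$-bounded path has a path in $[N]$.
\end{lemma}
\begin{proof}
Fix $l$. Let $f$ be either a function computable from $Z,N^{[0]},\ldots,N^{[l-1]}$, or the function which sends $e$ to the running time of the $e$-th machine on input $e$ with these oracles (and to $0$ if it diverges). Then $\Gamma^N$ eventually dominates $f$, so $f$ is $X$-bounded. Also $\{f\}$ is a $\Pi^0_1$ class relative to these oracles, so a $\Decide$ task puts $f$ into $[N]$. Thus $[N]$ is the Turing ideal generated by $Z$ and the columns of $N$, it is closed under the jump, and all its members are $X$-bounded. The last assertion of the lemma follows by another use of $\Decide$.

A \emph{frame} is a triple $(\gamma,\vec A,M)$ such that $\gamma$ is an opening, $\vec A,M$ passes $L_\gamma$, and $\vec A$ and all columns of $M$ belong to $[N]$. For example, $N$ forms a frame with $\gamma$ and $\vec A$ empty.

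Given a frame, consider a $\Pi^0_1$ class relative to $Z$, $\vec A$ and finitely many columns of $M$. If it has a member in $[N]$, then a $\Decide$ task gives it a member in $[M]$. Applying this to singletons as above, we see that $[M]$ is the Turing ideal generated by $Z$, $\vec A$ and the columns of $M$, and that it satisfies {\ACA}. Applying it to arbitrary classes, we see that $[M]$ and $[N]$ agree on all $\Pi^1_1$ statements with parameters in $[M]$. Moreover:
\begin{equation}\label{claims}
\text{if }M^{[i]}\text{ is a claim and }z\in[M]\text{, then }S_i(z)\text{ has a path in }[M].
\end{equation}
Indeed, $z$ has the same body as some column $M^{[l]}$, and the task $\Chk(i,l)$ provides the path.

\begin{claim}
If $(\gamma,\vec A,M)$ is a frame, $M=N$ or $M\in[N]$, and $\gamma$ has length $K-k$, then $[M]$ has order $k$.
\end{claim}
\begin{claimproof}
We use induction on $k$; the statement is arithmetic in the $\omega$-th jump of $Z\oplus X\oplus N$. We have just proved the case $k=0$.

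Let $k>0$, and consider a $\Pi^1_3$ sentence true in $[M]$. We may write it as
\[\forall Y\exists Y'\ \bigl(T_e(Y,Y',\vec A,M^{[0]},\ldots,M^{[l-1]})\text{ has no path}\bigr).\]
Choose $n\geq l$ with task $\Open(e)$, and let $M'=M^{[n]}$. If $M'$ were a claim then, by \eqref{claims}, its body would be a counterexample to the sentence in $[M]$. So $M'$ has tag $0$. The address $\gamma\cat\langle n\rangle$ has depth less than $K$, and therefore
\[\bigl(\gamma\cat\langle n\rangle,\ (\vec A,M^{[0]},\ldots,M^{[n-1]}),\ M'\bigr)\]
is a frame. The model $[M']$ is coded in $[M]$ and contains the parameters. It has order $k-1$ by the inductive hypothesis. It is a $\beta$-model in the sense of $[M]$, because both models agree with $[N]$ on $\Pi^1_1$ statements.

To see that $[M']$ satisfies the sentence, let $Y$ be the body of column $l'$ of $M'$. Choose $j$ with task $\Ask(l')$, and let $z$ be column $j$ of $M'$. Then
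\[\vec A,M^{[0]},\ldots,M^{[n-1]},1\cat Y,z\quad\text{passes}\quad R_{\gamma\cat\langle n+1\rangle}.\]
Let $i=z(0)$, so $i\leq n$. If $i<n$, then $M^{[i]}$ is a claim and $S_i(z)$ has no $X$-bounded path. Since $z\in[M]$, this contradicts \eqref{claims}. So $i=n$, and $T_e(Y,z^-,\vec A,M^{[0]},\ldots,M^{[l-1]})$ has no $X$-bounded path. In particular it has no path in $[M']$, and $z^-\in[M']$ is the required witness.
\end{claimproof}

The case $k=K$ of the claim completes the proof.
\end{proof}

It remains to deal with chains along which $X$ grows too slowly. The function $h$ in the next definition will be needed only for the labeled theorem.

\begin{definition}
Let $h$ be a function. For $x=(m,\sigma,z)\in L$, let $\nu_h(x)$ be the largest $n\leq m$ such that, for all $t<n$, $\Gamma^z(t)$ converges and $\Gamma^z(t)+h(t)\leq\sigma(0)$.

If $x\to y$ then $\nu_h(x)\leq\nu_h(y)$. The arrow is \emph{$h$-fast} if this inequality is strict, and \emph{$h$-slow} otherwise.
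\end{definition}

\begin{lemma}\label{fast}
No chain consists entirely of $h$-slow arrows. If a chain consists entirely of $h$-fast arrows, then $\Gamma^N$ and $h$ are $X$-bounded.
\end{lemma}
\begin{proof}
Along any chain $\Gamma^N$ is total, and both $m_{x_j}$ and $X(j)$ tend to infinity. So $\nu_h(x_j)$ is unbounded. If every arrow is $h$-fast, then $\nu_h(x_{t+1})>t$, and so $\Gamma^N(t)+h(t)\leq X(t+1)$ for all $t$.
\end{proof}

\begin{theorem}[\ATR]\label{main}
{\NTT} implies that for every $K$ and every $Z$ there is an $\omega$-model of order $K$ containing $Z$.
\end{theorem}
\begin{proof}
Suppose there is no such model, and take $h=0$. By Lemmas \ref{model} and \ref{fast}, there is no chain of fast arrows and no chain of slow arrows. So for each $x\in L$, the tree $F_0(x)$ of finite sequences of consecutive fast arrows starting at $x$ is well-founded, and so is the corresponding tree $F_1(x)$ for slow arrows. We regard these as closed terms with a single color. Let $g(x)$ have the two children $F_0(x)$ and $F_1(x)$, in two new colors.

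By Lemma \ref{calculus}(a), $g(x)\unrhd g(y)$ for all $x$ and $y$. If $x\to y$, then $F_i(y)$ is a child of $F_i(x)$ for some $i$, and $F_i(x)\rhd F_i(y)$ by Lemma \ref{calculus}(b). So $g(x)$ clashes with $g(y)$, and $g(x)\rhd g(y)$.

Take the terms of Theorem \ref{sequence}. By Lemma \ref{calculus}(c), the closed terms $t_n[g]$ satisfy $t_n[g]\rhd t_{n'}[g]$ whenever $n<n'$. By Lemma \ref{coding}, the graph trees $G(t_n[g])$ form a counterexample to {\NTT}.
\end{proof}

\begin{corollary}[\ATR]\label{soundness}
{\NTT} implies that every $\Pi^1_2$ sentence provable in {\SBI} or in {\RFN} is true. In particular, it implies {\TLPP} and Fra\"iss\'e's conjecture.
\end{corollary}
\begin{proof}
Suppose the sentence $\forall Z\neg\chi(Z)$ is false, where $\chi$ is $\Pi^1_1$. Choose $Z$ such that $\chi(Z)$ holds. Then $\chi(Z)$ holds in every $\omega$-model containing $Z$. By Theorem \ref{main} and Lemmas \ref{order_two} and \ref{compactness}, $\exists Z\chi(Z)$ is consistent with each of the two theories.

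Both {\TLPP} and Fra\"iss\'e's conjecture are $\Pi^1_2$ consequences of {\Pioo} \cite{towsner,montalban}.
\end{proof}

\begin{corollary}\label{unprovable}
{\NTT} is provable neither in {\RFN} nor in {\SBI}. In particular it is not provable in {\Pioo}, {\PiTR} or {\DBI}.
\end{corollary}
\begin{proof}
Each of the first two theories contains {\ATR}, and $\ATR+\NTT$ proves that each is consistent. So G\"odel's second incompleteness theorem applies. The other three theories are contained in {\SBI}.
\end{proof}

\section{The Labeled Tree Theorem}

Being a true $\Pi^1_2$ sentence, {\NTT} holds in every $\beta$-model, so it does not imply {\Pioo}. The labeled theorem is $\Pi^1_3$, and here there is no such obstacle. We will use the members of $L$ themselves as labels.

We refer to \cite{marcone96} for barriers. If $B$ is a barrier, $f$ is a function on $B$, and $Y$ is an infinite increasing sequence from the base of $B$, we write $f(Y)$ for the value of $f$ at the initial segment of $Y$ which lies in $B$. Then $f:B\to Q$ is \emph{bad} if $f(Y)\not\leq_Qf(Y^-)$ for all $Y$, and $Q$ is a bqo if there is no bad $f$. We use the clopen Ramsey theorem, which is provable in {\ATR} \cite[Section V.9]{simpson}. We also use the locally minimal bad array lemma, which is provable in {\Pioo} \cite{marcone96}:
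\begin{quote}
If $Q$ is a well-founded partial order and there is a bad function from $B$ to $Q$, then there is a bad function $g$ on a subbarrier $B'$ such that no bad function on a subbarrier of $B'$ is everywhere strictly below $g$.
\end{quote}

The complement of $\to$ need not be transitive. The following construction, which replaces it by a partial order, is essentially due to Pouzet \cite{pouzet} (see also \cite{fps}). We include the proof because we need the exact form of the statement.

\begin{definition}
Let $\to$ be an irreflexive relation on a set of numbers. By recursion on $y$, set $x\leq_Qy$ if either $x=y$, or $x<y$ and there is no $w\leq_Qx$ with $w\to y$.
\end{definition}

This relation is transitive. For if $x'<_Qx<_Qy$ and $w\leq_Qx'$, then inductively $w\leq_Qx$, so $w\to y$ fails. Thus $Q$ is a well-founded partial order, and $x\to y$ implies $x\not\leq_Qy$.

\begin{lemma}[\Pioo]\label{pouzet}
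If there is a bad function from a barrier $B$ to $Q$, then there is a function $g$ on a subbarrier of $B$ such that $g(Y)\to g(Y^-)$ for all $Y$.
\end{lemma}
\begin{proof}
Let $g$ be given by the locally minimal bad array lemma. The numbers $g(Y)$ and $g(Y^-)$ are never equal and cannot always decrease. So by the clopen Ramsey theorem, we may assume that $g(Y)<g(Y^-)$ for all $Y$, and that $g(Y)\to g(Y^-)$ holds either always or never. Suppose it never holds. Since $g(Y)\not\leq_Qg(Y^-)$, there is a least number $w(Y)$ such that $w(Y)<_Qg(Y)$ and $w(Y)\to g(Y^-)$.

On the sequences extending a given member $b$ of the barrier, $w$ is continuous and takes finitely many values. Choose a new base one element at a time. After choosing $a$, use the clopen Ramsey theorem to thin out the remaining elements so that $w$ is constant above each $b$ with $\max b=a$. This uses $\Sigma^1_1$ dependent choice, which is available in {\Pioo}. Now $w$ is a function on a subbarrier, and it is everywhere strictly below $g$. It is also bad, since $w(Y)\leq_Qw(Y^-)$ would give $w(Y)\leq_Qg(Y^-)$, contrary to $w(Y)\to g(Y^-)$. This contradicts the choice of $g$.
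\end{proof}

The lemma is a $\Pi^1_2$ sentence: a subbarrier is determined by an infinite subset of the base, and the condition on $g$ is arithmetic. By Corollary \ref{soundness}, it therefore follows from $\ATR+\NTT$.

\begin{theorem}[\ATR]\label{labeled}
{\LTT} implies that for every $K$ and every $Z$ there is a $\beta$-model of order $K$ containing $Z$.
\end{theorem}
\begin{proof}
{\LTT} implies {\NTT}, so we may use Lemma \ref{pouzet}. Let $Q$ be the partial order obtained from the relation $\to$ on $L$. If $Q$ were a bqo then, by the clopen Ramsey theorem, $Q\cup\{*\}$ would be a bqo. The labeled trees $G(t_n)$ given by Theorem \ref{sequence} and Lemma \ref{coding} would then contradict {\LTT}. So $Q$ is not a bqo, and there is a function $g$ from a barrier to $L$ such that $g(Y)\to g(Y^-)$ for all $Y$.

Each $Y$ now gives a chain $g(Y)\to g(Y^-)\to\cdots$, whose entries converge to a function $N_Y$. We have $N_Y=N_{Y^-}$, and each value of $N_Y$ depends only on a finite initial segment of $Y$. Given $Y$ and $Y'$, we can follow any initial segment of $Y$ by a tail of $Y'$, and therefore $N_Y=N_{Y'}$. Call this common function $N$.

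Let $h$ be any function. By the clopen Ramsey theorem there is a $Y$ whose chain consists entirely of $h$-fast arrows or entirely of $h$-slow arrows. By Lemma \ref{fast} the arrows are fast, and both $\Gamma^N$ and $h$ are $X$-bounded for this chain. By Lemma \ref{model}, $[N]$ is a model of order $K$ containing $Z$, and every tree in $[N]$ which has $h$ as a path has a path in $[N]$. Since $N$ does not depend on $h$, $[N]$ is a $\beta$-model.
\end{proof}

\begin{corollary}[\ATR]\label{labeled_cor}
{\LTT} implies that every $\Pi^1_3$ sentence provable in {\SBI} or in {\RFN} is true. In particular, it implies {\Pioo} and {\PiTR}.
\end{corollary}
\begin{proof}
A true $\Pi^1_2$ statement $\chi(Z)$ holds in every $\beta$-model containing $Z$. So the proof of Corollary \ref{soundness} applies, with Theorem \ref{labeled} in place of Theorem \ref{main}. Over {\ATR}, the axioms of {\Pioo} and {\PiTR} are $\Pi^1_3$.
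\end{proof}

\end{document}
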